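\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{te}{Theorem}[section]
\newtheorem{p}[te]{Proposition}
\newtheorem{lemma}[te]{Lemma}
\newtheorem{conjecture}[te]{Conjecture}
\newtheorem*{mte}{Main Theorem}
\theoremstyle{definition}
\newtheorem{de}[te]{Definition}
\newtheorem*{open}{Open problem}
\theoremstyle{remark}
\newtheorem{ex}[te]{Example}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\vp}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator{\out}{out}

\begin{document}

\title{Almost every equation is unstable in permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a long random word in $k\geqslant2$ letters is not stable in permutations. There are permutations of $n$ points that satisfy the equation at all but boundedly many points and stay a definite Hamming distance away from every exact solution, even one that uses arbitrarily many extra points. The result extends to random systems of equations, and to fundamental groups of polygonal complexes with $3$-connected links and large faces.
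\end{abstract}

\maketitle

\section{Introduction}

Which equations between permutations are stable? A system of equations is \emph{stable} if permutations that satisfy it at most points can be turned into an exact solution by changing few of their values. Glebsky and Rivera \cite{GR} studied this property in connection with sofic groups. Arzhantseva and P\u aunescu \cite{AP} proved that the commutator is stable, and raised the problem of deciding stability for other relator words.

The answer is now known for several special families. Stable amenable groups are characterized by their invariant random subgroups \cite{BLT}. Infinite sofic Kazhdan groups are not stable \cite{BL}. That observation led Becker and Lubotzky to two weaker notions: in \emph{flexible} stability the exact solution may use a few extra points, and in \emph{very flexible} stability it may use any number of them. Surface groups are flexibly stable \cite{LLM}, and so is $SL_d(\zz)$ for $d\geqslant6$ \cite{Th}. On the other side, very flexible stability fails for sofic groups that are not residually finite, for Abels' groups \cite{Wil}, and for products such as $F_2\times\zz$ \cite{Io}.

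None of these results says what happens for a typical equation. A random one-relator group is hyperbolic, non-amenable and residually finite, it does not have property (T), and it contains no $\zz^2$. It also has fewer equations than unknowns, which might suggest that there is enough room to correct errors. Our main result is that there is not.

A \emph{random group} has $k\geqslant2$ generators, and its relators are independent uniformly chosen cyclically reduced words of length $L$. In the \emph{few-relator model} their number $m\geqslant1$ is fixed. At \emph{density} $d$ it is $\lfloor(2k-1)^{dL}\rfloor$.

\begin{mte}
In the few-relator model, for all $k\geqslant2$ and $m\geqslant1$, and at every density $0<d<1/6$, the following holds with probability tending to $1$ as $L\to\infty$. There are $\vp>0$, $C<\infty$ and, for arbitrarily large $n$, permutations $p_1,\dots,p_k\in\Sym(n)$ such that:
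\begin{enumerate}[(i)]
\item each relator, evaluated at $p_1,\dots,p_k$, moves at most $C$ points;
\item for every exact solution $q_1,\dots,q_k\in\Sym(N)$ with $N\geqslant n$, some $q_i$ differs from $p_i$ at $\vp n$ or more of the original $n$ points.
\end{enumerate}
In particular, a random group is not stable, not flexibly stable and not very flexibly stable.
\end{mte}

We call a group with properties (i) and (ii) \emph{strongly unstable}, see Definition~\ref{def:stab}. The Main Theorem comes from a deterministic criterion. Recall that a graph is \emph{$3$-connected} if it has at least four vertices and stays connected when any two are deleted.

\begin{te}\label{thm:poly}
For every $D\geqslant4$ there is $\ell_0$ with the following property. Let $K$ be a finite connected polygonal complex whose vertex links are simple $3$-connected graphs with at most $D$ vertices. Suppose that, for some $\ell\geqslant\ell_0$, every face has between $\ell$ and $\ell^2$ sides. Then $\pi_1K$ is strongly unstable.
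\end{te}

The connectivity cannot be lowered to $2$: if the links are cycles, then $K$ is a surface and \cite{LLM} applies. Theorem~\ref{thm:poly} yields explicit unstable words, Coxeter groups and building lattices, which are collected in Section~\ref{sec:ex}. We pass from it to random groups through the subgroups found by Calegari and Wilton \cite{CW}.

The proof uses the language of coverings, as in \cite{CL}. It is guided by a principle from coding theory: a sparse system of parity checks with good expansion and little redundancy cannot be tested locally \cite{BHR,BGKSV}. We build a tower of finite covers of $K$ with bounded second homology, in which almost parallel sections can be corrected as for expander codes \cite{SS}. A double cover branched over two faces then cannot be repaired.

The difficulty is that the required expansion is lossless, while covers of a $2$-complex cannot be sampled edge by edge. Double covers can be sampled, by linear algebra. We therefore prove that towers of random double covers of a graph are lossless expanders on small sets (Theorem~\ref{thm:tower}). Towers of double covers were used for spectral expansion by Bilu and Linial \cite{BiL}. The closest result to ours is in \cite{MH}, where lossless expansion is proved for towers of random lifts of increasing degree, also by following the projections of a set to the lower levels. Here the degree has to stay equal to $2$.

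Our method does not reach densities $d\geqslant1/6$, and it leaves two natural questions.

\begin{conjecture}
A one-ended cubulated hyperbolic group that is very flexibly stable is virtually a surface group or splits over a virtually cyclic subgroup.
\end{conjecture}

\begin{open}
Is a random one-relator group weakly stable in the sense of \cite{AP}? We do not show that our almost solutions are sofic approximations.
\end{open}

\section{Strong instability}

Let $G=\langle x_1,\dots,x_k\mid R\rangle$ be a finite presentation. For $p\in\Sym(n)$ and $q\in\Sym(N)$ with $N\geqslant n$, put $d(p,q)=\frac1n|\{i\leqslant n:p(i)\neq q(i)\}|$. A \emph{solution} is a $k$-tuple of permutations on which all relators are trivial. A tuple $(p_i)$ in $\Sym(n)$ is \emph{$\vp$-close to a solution} if there is a solution $(q_i)$ in some $\Sym(N)$, $N\geqslant n$, with $d(p_i,q_i)<\vp$ for all $i$.

\begin{de}\label{def:stab}
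The group $G$ is \emph{very flexibly stable} if for every $\vp>0$ there is $\delta>0$ such that, for all $n$, every tuple in $\Sym(n)$ on which each relator moves fewer than $\delta n$ points is $\vp$-close to a solution.

It is \emph{strongly unstable} if there are $\vp>0$, $C<\infty$ and, for arbitrarily large $n$, a tuple in $\Sym(n)$ on which each relator moves at most $C$ points and which is not $\vp$-close to a solution.
\end{de}

The induction in the next lemma is that of \cite[Lemma 3.3]{Io}.

\begin{lemma}\label{lem:retract}
Strong instability does not depend on the finite presentation. If a finite index subgroup $G_0\leqslant G$ retracts onto a strongly unstable group $H$, then $G$ is strongly unstable.
\end{lemma}

\begin{proof}
Consider sequences of maps $\sigma_n\colon G\to\Sym(\Omega_n)$ with $|\Omega_n|\to\infty$. Say that $(\sigma_n)$ has \emph{bounded defect} if, for all $g,h$, the permutations $\sigma_n(gh)$ and $\sigma_n(g)\sigma_n(h)$ differ at a number of points bounded independently of $n$. Say that it is \emph{correctable} if there are finite $G$-sets containing the $\Omega_n$ such that, for each $g$, we have $\sigma_n(g)x=gx$ for all but $o(|\Omega_n|)$ points $x\in\Omega_n$. Writing each element as a fixed word, we see that $G$ is strongly unstable if and only if it has a sequence of bounded defect with no correctable subsequence. This proves the first claim.

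Compose such a sequence for $H$ with the retraction. We get such a sequence $(\sigma_n)$ for $G_0$, since a correction would restrict to $H$. Choose a section $s\colon G/G_0\to G$ with $s(G_0)=1$, and let $g\in G$ act on $G/G_0\times\Omega_n$ by
\[(t,x)\mapsto\big(gt,\ \sigma_n(s(gt)^{-1}gs(t))x\big).\]
This sequence has bounded defect. A correction of a subsequence, restricted to $G_0$ and to $\{G_0\}\times\Omega_n$, would correct a subsequence of $(\sigma_n)$.
\end{proof}

\section{Towers of double covers}

A function $\alpha\colon E(\Gamma)\to\ff_2$ defines a double cover of a graph $\Gamma$, with vertex set $V(\Gamma)\times\ff_2$, in which the lifts of $e$ change the second coordinate by $\alpha(e)$.

In this section $\Gamma_0$ is a finite graph without loops, of degree at most $D$, and $\Gamma_{i+1}$ is the double cover of $\Gamma_i$ defined by a random function $\alpha_i$. We assume:
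\begin{enumerate}
\item[(U)] conditionally on $\alpha_0,\dots,\alpha_{i-1}$, the restriction of $\alpha_i$ to any set of edges that contains no whole fibre of $\Gamma_i\to\Gamma_0$ is uniformly distributed.
\end{enumerate}

\begin{te}\label{thm:tower}
Almost surely, for every $\eta>0$ there is $\vp>0$ such that, for all $n$, every subgraph $A\subseteq\Gamma_n$ with $|V(A)|\leqslant\vp2^n$ satisfies $|E(A)|\leqslant(1+\eta)|V(A)|$.
\end{te}

Write $b_1(H)$ for the cycle rank of a graph $H$, and put $h_0=|E(\Gamma_0)|$. A subgraph $H\subseteq\Gamma_i$ lifts isomorphically to $\Gamma_{i+1}$ exactly when $\alpha_i$ vanishes on its cycles. If $H$ is connected, it then has two such lifts. Deleting one edge from each whole fibre in $H$, we get from (U) that
\begin{equation}\label{eq:lift}
\mathbb P(H\text{ lifts isomorphically}\mid\alpha_0,\dots,\alpha_{i-1})\leqslant2^{h_0-b_1(H)}.
\end{equation}
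The term $h_0$ can be omitted if $H$ has fewer than $2^i$ edges.

\subsection{Three counting lemmas}

We start with very small subgraphs. As in \cite{HMMP}, they are controlled by the absence of short bicycles.

\begin{lemma}\label{lem:small}
Let $\gamma>0$. Almost surely, for all large $n$, every non-empty subgraph $H\subseteq\Gamma_n$ with $|E(H)|\geqslant(1+\gamma)|V(H)|$ has at least $n^2$ vertices.
\end{lemma}

\begin{proof}
A \emph{bicycle} is a connected graph of minimal degree at least $2$ that is not a cycle. It has $b_1\geqslant2$, and its image under a covering is a bicycle. Put $s=\lfloor n^{1/3}\rfloor$. Consider a bicycle $H_n\subseteq\Gamma_n$ with at most $s$ vertices and edges in total, and its images $H_i\subseteq\Gamma_i$.

Call $i<n$ exceptional if $2^i\leqslant s$ or $H_{i+1}\to H_i$ is not an isomorphism. There are at most $2s$ exceptional levels. At each of them there are at most $4^s$ choices for $H_{i+1}$, given $H_i$. At any other level the expected number of choices is at most $2\cdot2^{-2}$. So the expected number of such bicycles is
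\[O\big((n+1)^{2s}\,4^{2s^2}\,2^{-(n-2s)}\big).\]
This is summable. Hence, almost surely, there are none for large $n$.

Now take $H$ as in the statement. Grow a ball in $H$ until the number of edges leaving it is less than $\gamma$ times its number of vertices. Remove the ball and repeat. Each step of growth multiplies the number of vertices by at least $1+\gamma/D$, so all radii are $O(\log|V(H)|)$. Since $|E(H)|\geqslant(1+\gamma)|V(H)|$, one of the balls spans more edges than vertices. A breadth-first tree of this ball, with two more edges, contains a bicycle of size $O(\log|V(H)|)$. Therefore $\log|V(H)|\geqslant cn^{1/3}$ with $c=c(\gamma,D)>0$.
\end{proof}

\begin{lemma}\label{lem:fast}
Let $\gamma>0$ and let $k\geqslant(D+1)/\gamma$ be an integer. Almost surely, for all large $i$, every set $S\subseteq V(\Gamma_{i+k})$ that injects into $\Gamma_i$ spans at most $(1+\gamma)|S|$ edges.
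\end{lemma}

\begin{proof}
Otherwise some connected subgraph of $\Gamma_i$ with $s$ vertices and $b_1\geqslant\gamma s$ lifts isomorphically to $\Gamma_{i+k}$. By Lemma~\ref{lem:small} we may assume $s\geqslant i^2$. There are at most $|V(\Gamma_i)|2^{Ds}$ connected subgraphs with $s$ vertices. By \eqref{eq:lift}, the expected number of such lifts is at most
\[\sum_{s\geqslant i^2}|V(\Gamma_i)|\,2^{Ds}\,2^{k(1+h_0-\gamma s)}=O(2^{i-i^2}),\]
which is summable.
\end{proof}

Let $\Gamma'\subseteq\Gamma_i$ be a subgraph, and let $S\subseteq V(\Gamma_{i+b})$ lie over $V(\Gamma')$. Among the lifts to $\Gamma_{i+b}$ of the edges of $\Gamma'$, let $\inn(S)$ count those with both ends in $S$, and $\out(S)$ those with exactly one end in $S$.

\begin{lemma}\label{lem:iso}
For every $\eta>0$ there are $b\geqslant1$ and $C$ such that, almost surely, the following holds for all large $i$. For every subgraph $\Gamma'\subseteq\Gamma_i$ and every set $S\subseteq V(\Gamma_{i+b})$ over $V(\Gamma')$ that injects into $\Gamma_{i+b-1}$,
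\begin{equation}\label{eq:iso}
\inn(S)\leqslant(1+\eta)|S|+C\out(S).
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma=\eta/2$ and take $k$ as in Lemma~\ref{lem:fast}. Choose integers $\mu$ and $C_1\geqslant2$ so large that $D/\mu+D\,\mathsf h(1/C_1)\leqslant\gamma/4$, where $\mathsf h$ is the binary entropy function. Let $t=\lceil2\mu D/\gamma\rceil$ and $b=kt$. Write $s=|S|$, and let $m(v)$ be the number of points of $S$ over $v\in V(\Gamma_i)$.

\emph{Case 1: $m(v)\leqslant2\mu$ for all $v$.} The sizes of the images of $S$ at the levels $i,i+k,\dots,i+tk$ are non-decreasing and at most $s$. So for two consecutive ones, $i'$ and $i'+k$, they differ by at most $s/t$. For $1\leqslant r\leqslant2\mu$, let $S_r$ be the set of vertices of $\Gamma_{i'+k}$ with at least $r$ points of $S$ over them. Then $\sum_r|S_r|=s$, and $\inn(S)$ is at most the sum of the numbers of edges spanned by the $S_r$. Each $S_r$ injects into $\Gamma_{i'}$ after deleting at most $s/t$ vertices. Lemma~\ref{lem:fast} gives
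\[\inn(S)\leqslant(1+\gamma)s+2\mu Ds/t\leqslant(1+\eta)s.\]

\emph{Case 2: every non-zero $m(v)$ is at least $\mu$.} We show \eqref{eq:iso} with the constant $C_1$. Suppose that it fails. Then $\out(S)\leqslant Ds/C_1$. In the graph formed by $S$ and the edges counted by $\inn(S)$, let $H$ be the union of the components with at least $1+\gamma$ edges per vertex. Then $b_1(H)\geqslant\gamma s$. By Lemma~\ref{lem:small}, we have $s\geqslant i^2$ and $H$ has at most $s/i^2$ components. The image $\bar H\subseteq\Gamma_{i+b-1}$ is isomorphic to $H$.

We count the possible $\bar H$ for a given $s$, without reference to $\Gamma'$ or $\alpha_{i+b-1}$. Specify a root in each component, in $2^{O(s/i)}$ ways, and explore from the roots. On first meeting the fibre of a vertex of $\Gamma_i$, specify the edges of $\Gamma'$ at that vertex. This happens at most $s/\mu$ times, giving $2^{Ds/\mu}$ possibilities. The exploration examines at most $Ds$ half-edges over $\Gamma'$, and at most $Ds/C_1$ of them are absent from $\bar H$. Specifying these gives at most $2^{Ds\,\mathsf h(1/C_1)}$ possibilities.

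For large $i$ there are thus at most $2^{\gamma s/2}$ candidates for $\bar H$. By \eqref{eq:lift}, each lifts with probability at most $2^{h_0-\gamma s}$. The sum over $i$ and $s\geqslant i^2$ converges, so almost surely no such $S$ exists for large $i$.

\emph{General case.} Choose an integer $\lambda\in[\mu,2\mu)$ uniformly, and split $S$ into the part over $\{m\leqslant\lambda\}$ and the part over $\{m>\lambda\}$. An edge $uv$ of $\Gamma'$ contributes at least $|m(u)-m(v)|$ to $\out(S)$. Its ends are separated with probability at most $|m(u)-m(v)|/\mu$, and it then has at most $2\mu$ lifts inside $S$. So, for some $\lambda$, at most $2\out(S)$ of the edges counted by $\inn(S)$ join the two parts. The two cases give \eqref{eq:iso} with $C=3C_1+2$.
\end{proof}

\subsection{An entropy inequality}

A sparse set may lose its density very slowly, over many levels. We handle this by adding up the losses.

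\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Fix $\eta>0$, and a tower in which Lemma~\ref{lem:iso} holds for all $i\geqslant i_0$. We prove the theorem with $3\eta$ in place of $\eta$; letting $\eta$ run through a sequence tending to $0$ finishes the proof. Implied constants do not depend on $n$ or $A$. By decreasing $\vp$ we may assume $n\geqslant i_0+b$. Let $A\subseteq\Gamma_n$ have $\nu\geqslant1$ vertices and $\nu'\geqslant\nu$ edges, so that $\nu'\leqslant D\nu$.

For a vertex or an edge $x$ of $\Gamma_i$, $i\leqslant n$, let $a(x)$ be the number of its lifts that belong to $A$. If $v$ is an end of $e$, then $a(e)\leqslant a(v)$. Define
\[\mathcal V_i=\sum_va(v)\log(2^ia(v)),\qquad\mathcal E_i=\sum_ea(e)\log(2^ia(e)),\qquad\mathcal R_i=\sum_{(v,e)}a(e)\log\frac{a(e)}{a(v)},\]
where the sums are over the vertices, the edges and the incident pairs of $\Gamma_i$, and terms with zero coefficient are omitted. We have $-D\nu\leqslant\mathcal R_i\leqslant0$.

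Fix $i$ with $i_0\leqslant i\leqslant n-b$. For a vertex or an edge $x$ of $\Gamma_{i+b}$, let $\bar x$ be its image in $\Gamma_i$, and let $x^*$ be the other lift of its image in $\Gamma_{i+b-1}$. Put $r(x)=\sqrt{a(x)/a(\bar x)}$, with $r(x)=0$ if $a(\bar x)=0$. The lifts of an incident pair $(\bar v,\bar e)$ with $a(\bar e)>0$ carry two probability vectors, $r(e)^2$ and $r(v)^2$. The difference $\mathcal R_{i+b}-\mathcal R_i$ is the sum of their relative entropies, with weights $a(\bar e)$. Relative entropy dominates the squared Hellinger distance, so
\begin{equation}\label{eq:hell}
\sum_{(v,e)}a(\bar e)\,(r(e)-r(v))^2\leqslant\mathcal R_{i+b}-\mathcal R_i.
\end{equation}

Let $\Phi(x,y)=x\log x+y\log y-(x+y)\log\frac{x+y}2$. For $s,t\geqslant0$, put $g(s,t)=\sqrt{\Phi(s^2,t^2)}$ if $s>t$, and $g(s,t)=0$ otherwise. On the unit quarter circle, $\Phi(s^2,t^2)$ is $C^1$ and positive except at $s=t$, where it is smooth with a non-degenerate zero. As $g$ is homogeneous of degree one, it is Lipschitz.

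Set $F(x)=g(r(x),r(x^*))$. Then $F(x)F(x^*)=0$, and homogeneity gives
\[\Delta\mathcal V:=\mathcal V_{i+b}-\mathcal V_{i+b-1}=\sum_va(\bar v)F(v)^2,\qquad\Delta\mathcal E:=\mathcal E_{i+b}-\mathcal E_{i+b-1}=\sum_ea(\bar e)F(e)^2.\]
If $(v,e)$ is an incident pair, so is $(v^*,e^*)$. Hence \eqref{eq:hell} implies
\begin{equation}\label{eq:dir}
\sum_{(v,e)}a(\bar e)\,(F(e)-F(v))^2=O(\mathcal R_{i+b}-\mathcal R_i).
\end{equation}

For $\lambda,\tau>0$, apply \eqref{eq:iso} to the subgraph $\Gamma'=\{a>\lambda\}$ of $\Gamma_i$ and the set $S=\{v:a(\bar v)>\lambda,\ F(v)^2>\tau\}$. Integrating over $\lambda$ and $\tau$, we obtain
\[\sum_{e=uv}a(\bar e)\min(F(u)^2,F(v)^2)\leqslant(1+\eta)\Delta\mathcal V+C\sum_{e=uv}a(\bar e)\,|F(u)^2-F(v)^2|.\]
Consequently
\[\Delta\mathcal E\leqslant(1+\eta)\Delta\mathcal V+(C+1)\sum_{(v,e)}a(\bar e)\,|F(e)^2-F(v)^2|.\]
Use $|x^2-y^2|\leqslant\kappa y^2+(1+\kappa^{-1})(x-y)^2$ with $\kappa=\eta/(D(C+1))$. Since $\sum_{(v,e)}a(\bar e)F(v)^2\leqslant D\,\Delta\mathcal V$, the estimate \eqref{eq:dir} gives
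\[\Delta\mathcal E\leqslant(1+2\eta)\Delta\mathcal V+O(\mathcal R_{i+b}-\mathcal R_i).\]

Sum over $i_0\leqslant i\leqslant n-b$. The error terms telescope to $O(\nu)$. With $i_1=i_0+b-1$, we get
\[\mathcal E_n-\mathcal E_{i_1}\leqslant(1+2\eta)(\mathcal V_n-\mathcal V_{i_1})+O(\nu).\]
Put $\Lambda=\log(2^n/\nu)$. The graph $\Gamma_{i_1}$ is fixed, so $\mathcal V_n-\mathcal V_{i_1}=\nu\Lambda+O(\nu)$ and $\mathcal E_n-\mathcal E_{i_1}=\nu'\Lambda+O(\nu)$. Thus $\nu'\leqslant(1+3\eta)\nu$ as soon as $\Lambda$ is large enough.
\end{proof}

\section{Polygonal complexes and windows}\label{sec:win}

Until the end of Section~\ref{sec:correct}, $K$ is as in Theorem~\ref{thm:poly}, and $\ell$ is large in terms of $D$. Every vertex has degree at most $D$, and every edge lies on at least $3$ and at most $D$ faces. We write $|f|$ for the number of sides of a face $f$.

We use the following theorem of Agol \cite{Ag} and Haglund--Wise \cite{HW}.

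\begin{te}\label{thm:agol}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. Then $G$ is residually finite. If $H\leqslant G$ is quasiconvex, then some finite index subgroup of $G$ retracts onto a finite index subgroup of $H$.
\end{te}

\begin{lemma}\label{lem:geom}
The group $\pi_1K$ is residually finite. In the universal cover $\tilde K$:
\begin{enumerate}[(a)]
\item faces are embedded, and two faces share at most one edge;
\item every embedded cycle contains all but at most three edges of some face;
\item if any two edges of a set $T$ that lie on a common face are separated on it by at least two edges, then the incidence graph between $T$ and the faces is a forest.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut a regular Euclidean hexagon into six kites, along the segments from its centre to the midpoints of its sides. Metrize each face $f$ as a union of $|f|$ such kites around its centre. Corners have angle $2\pi/3$ and links are simple, so $\tilde K$ is CAT(0) by the link condition \cite[II.5]{BH}. Faces are locally convex, hence embedded and convex. The intersection of two faces is connected and cannot contain a corner. This gives (a).

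The pieces of $K$ are single edges, so $K$ satisfies $C'(1/6)$. Then (b) is Greendlinger's lemma \cite[V.4]{LS}. Also, $\pi_1K$ is hyperbolic and cubulated \cite{Wi}, and so residually finite.

For (c), join the centre of each face to the midpoints of its edges in $T$. A reduced path in this graph is a local geodesic, so it cannot close up.
\end{proof}

By Lemma~\ref{lem:retract}, we may replace $K$ by a finite cover. We thus assume that the balls of radius $10\ell^2$ in the $1$-skeleton of $\tilde K$ embed in $K$. In particular (a) holds in $K$ and in all its covers.

Put $J=32D^3$. Orient each face $f$, and divide its boundary into $J$ consecutive arcs $W_1(f),\dots,W_J(f)$, each with $\lfloor|f|/J\rfloor$ or $\lceil|f|/J\rceil$ edges. We call $W_j(f)$ the \emph{$j$-window} of $f$. An edge is \emph{$j$-private} if it lies in the $j$-window of exactly one face.

\begin{de}
Let $T_j$ be the set of edges $e$ with the following property. On every face $f$ containing $e$, the five consecutive edges centred at $e$ lie in $W_j(f)$, and the four other than $e$ are $j$-private.
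\end{de}

Edges of $T_j$ are not $j$-private, so Lemma~\ref{lem:geom}(c) applies to $T_j$. Moreover, no edge of $T_j$ lies in a $j'$-window with $j'\neq j$.

\begin{lemma}\label{lem:win}
The windows and subsets $U_j\subseteq T_j$ can be chosen so that, for each $j$, every face contains at least $D^4$ edges of $U_j$ and at least one edge of $T_j\setminus U_j$.
\end{lemma}

\begin{proof}
Rotate the subdivision of each face uniformly at random, and toss a fair coin for each edge, all independently. Let $U_j$ consist of the edges of $T_j$ showing heads. Fix $f$ and $j$, and condition on the rotation of $f$. Choose at least $\ell/(100J)$ edges in $W_j(f)$, at least $30$ apart from each other, and not among its first two or last two edges.

For a chosen edge $e$, let $N(e)$ be the union of the five-edge arcs centred at $e$ on the faces through $e$. Each face through $e$ other than $f$ has this arc in its $j$-window with probability at least $1/(2J)$. At most $4D^2$ further faces contain an edge of $N(e)$. Each of them contains at most $D$ such edges, so its $j$-window avoids them with probability at least $1-2D/J\geqslant1/2$. Hence the events $e\in U_j$ and $e\in T_j\setminus U_j$ both have probability at least $(2J)^{-D}2^{-4D^2-1}$.

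The outcomes for different chosen edges are independent. Indeed, suppose that a face $g\neq f$ contains an edge of $N(e)$ and an edge of $N(e')$. In $\tilde K$ we get a closed path made of a long arc of at most half of $\partial f$, an arc of at most half of $\partial g$, and at most two other edges. By (a), some edge is traversed only once, so the path contains an embedded cycle. This cycle has at most $|f|/2+3$ edges on $f$, at most $|g|/2+3$ on $g$, and at most $4$ on any other face. This contradicts (b).

By Chernoff's bound, the conclusion fails at $f$ with probability at most $2Je^{-c\ell}$, where $c=c(D)>0$. This event is independent of the family of corresponding events at all but $(D\ell^2)^5$ faces. For large $\ell$, the Lov\'asz local lemma \cite[Chapter 5]{AS} completes the proof.
\end{proof}

We fix this choice, as well as an orientation of the edges, with $o(e)$ the origin of $e$. All these data are pulled back to every cover $X$ of $K$. Let $M_j(X)$ be the $1$-skeleton of $X$ with the edges of $T_j$ deleted. For a set of edges $T$, let $Z(X,T)$ be the space of finitely supported $2$-chains whose boundary vanishes on $T$. Coefficients are in $\ff_2$ unless indicated. For $e\in T_j$ on a face $f$, let $\gamma(f,e)$ be the path along $W_j(f)$ from its starting point to $o(e)$.

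\section{A tower of complexes}

Put $\theta=1/(32D^3\ell^2)$. The goal of this section is the following statement.

\begin{p}\label{prop:tower}
There are finite covers $\cdots\to X_2\to X_1\to X_0\to K_1\to K$, with $X_{n+1}\to X_n$ of degree $2$ and $X_0\to K_1$ of degree at least $2$, and there is $\vp_0>0$ such that, for all $n$ and $j$:
\begin{enumerate}[(i)]
\item every mod $2$ two-cycle of $X_n$ is pulled back from $K_1$;
\item every subgraph $A\subseteq M_j(X_n)$ with $|V(A)|\leqslant\vp_02^n$ satisfies $b_1(A)\leqslant\theta|V(A)|$.
\end{enumerate}
\end{p}

\subsection{The base of the tower}

The leading-term argument below is in the spirit of \cite{Ki}. We also use L\"uck's approximation theorem \cite{Lu}, in this form: if a matrix over $\zz G$ is injective on $\ell^2$, then its kernel has dimension $o([G:G_i])$ over $\rr[G/G_i]$, for any nested sequence of finite index normal subgroups $G_i$ with trivial intersection.

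\begin{lemma}\label{lem:ab}
There is a finite connected cover $K_1\to K$ such that, for every $j$, the graph $M_j(K_1)$ has girth at least $2/\theta$ and $Z(K_1^{ab},U_j)=0$. Here $K_1^{ab}$ is the maximal free abelian cover of $K_1$.
\end{lemma}

\begin{proof}
We first show that a square-summable real $2$-chain $z$ on $\tilde K$ whose boundary vanishes on $U_j$ is zero. For $t>0$, let $P_t$ be the finite set of faces with $|z|\geqslant t$. At least $D^3|P_t|$ edges of $U_j$ lie on these faces, and each of them lies on two faces of $P_{t/D}$. By Lemma~\ref{lem:geom}(c), $|P_{t/D}|\geqslant D^3|P_t|$. If $P_t\neq\emptyset$, iteration gives $\|z\|^2\geqslant t^2D^r$ for all $r$, which is absurd.

By Lemma~\ref{lem:geom}(b), $M_j(\tilde K)$ is a forest. Residual finiteness and L\"uck's theorem now give a finite normal cover $K_1$ with the required girth and with
\begin{equation}\label{eq:luck}
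\dim Z(K_1,U_j;\rr)<\ell^{-2}\deg(K_1/K)\qquad\text{for all }j.
\end{equation}

Suppose that $0\neq z\in Z(K_1^{ab},U_j)$. Fix an invariant total order on the deck group $\zz^r$ of $K_1^{ab}$. It orders the lifts of each cell of $K_1$. Let $P$ be the set of faces of $K_1$ having a lift in the support of $z$, and let $\hat f$ be the least such lift of $f\in P$.

For an edge $e\in U_j$ on a face of $P$, let $\hat e$ be its least lift lying on a face of the support. Every face of the support through $\hat e$ has the form $\hat f$, since otherwise a translation would give a smaller lift of $e$. There are at least two such faces. Choose two, $\hat f$ and $\hat f'$, and join $f$ to $f'$ by an edge named $e$. We obtain a multigraph $\Theta$ on $P$ with at least $D^3|P|$ edges. Its real cycle space has dimension at least $|P|$.

Send the edge $e$ of $\Theta$, oriented from $f$ to $f'$, to the $1$-chain $\gamma(f,e)-\gamma(f',e)$ of $K_1$. This linear map is injective. Indeed, given a non-zero combination, take a face $f$ incident to its support, and the last edge $e$ in $W_j(f)$ that belongs to the support and is incident to $f$ in $\Theta$. The $j$-private edge just before $e$ on $f$ has non-zero coefficient in the image.

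Cycles of $\Theta$ are sent to cycles that lift to $K_1^{ab}$, hence to real boundaries. These are supported in the $j$-windows of the faces of $P$, so they avoid $U_{j'}$ for $j'\neq j$. Thus $B=\partial Z(K_1,U_{j'};\rr)$ contains a subspace of dimension at least $|P|$ supported on at most $\ell^2|P|$ edges. The orthogonal projection onto $B$ therefore has a diagonal entry at least $\ell^{-2}$. This projection commutes with the deck group of $K_1\to K$, so its trace is at least $\ell^{-2}\deg(K_1/K)$. This contradicts \eqref{eq:luck}.
\end{proof}

Let $h$ be the number of faces of $K_1$.

\begin{lemma}\label{lem:cyc}
For every large prime $q$ there is a cyclic cover $X_0\to K_1$ of degree $q$ such that, for all $j$, every element of $Z(X_0,U_j)$ is pulled back from $K_1$.
\end{lemma}

\begin{proof}
The Euler characteristic of $K_1$ is negative, so the deck group $\zz^r$ is non-trivial. By Lemma~\ref{lem:ab}, the boundary matrix of $K_1^{ab}$, restricted to $U_j$, has a non-zero $h\times h$ minor in $\ff_2[\zz^r]$. Choose an epimorphism $\zz^r\to\zz$ that sends these $J$ minors to non-zero elements $\Delta_j\in\ff_2[t^{\pm1}]$. Reduction modulo $q$ defines $X_0$.

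For large $q$, each $\Delta_j$ is coprime to $\Sigma=1+t+\dots+t^{q-1}$. An element of $Z(X_0,U_j)$ is a vector over $\ff_2[t]/(t^q-1)$ annihilated by $\Delta_j$. Its entries are therefore multiples of $\Sigma$, so it is invariant under the deck group.
\end{proof}

\subsection{The random covers}

\begin{proof}[Proof of Proposition~\ref{prop:tower}]
Take $X_0$ as in Lemma~\ref{lem:cyc}. Let $X_{i+1}$ be the double cover of $X_i$ defined by a uniformly random cocycle $\alpha_i\in Z^1(X_i;\ff_2)$. The kernel of the push-forward $Z(X_{i+1},T)\to Z(X_i,T)$ consists of the pull-backs of elements of $Z(X_i,T)$. In particular,
\begin{equation}\label{eq:dim}
\dim Z(X_i,U_j)\leqslant2^ih.
\end{equation}
Call $X_i$ \emph{good} if, for all $j$, every element of $Z(X_i,T_j)$ is pulled back from $K_1$. The complex $X_0$ is good, and a good complex satisfies (i).

Suppose that $X_i$ is good, and let $W$ be a set of edges disjoint from some $T_j$. The linear relations satisfied by all cocycles on $W$ are the boundaries supported in $W$. These lie in $\partial Z(X_i,T_j)$, so they are pulled back from $K_1$. We conclude:
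\begin{enumerate}
\item[($*$)] $\alpha_i|_W$ is uniform on a subspace of codimension at most $h$, and is uniform on $\ff_2^W$ if $W$ contains no whole fibre over $K_1$.
\end{enumerate}

We now bound the probability that $X_{i+1}$ is not good. Suppose that $z'\in Z(X_{i+1},T_j)$ is not pulled back from $K_1$. Its push-forward $z\in Z(X_i,T_j)$ is then non-zero. Label the lifts $(f,0)$, $(f,1)$ of a face $f$ by the sheet on which their $j$-window starts, and write $z'(f,t)=y(f)+tz(f)$. The lift of $e\in T_j$ with origin on sheet $0$ lies on the faces $(f,\alpha_i(\gamma(f,e)))$ with $f\ni e$. Therefore
\begin{equation}\label{eq:cap}
(\partial y)(e)=\sum_{f\ni e}z(f)\,\alpha_i(\gamma(f,e))\qquad(e\in T_j).
\end{equation}

Fix $j$ and $z\neq0$. Let $W$ be the union of the $j$-windows. The right side of \eqref{eq:cap} is a linear function $v$ of $\alpha_i|_W$. Let $Q\subseteq\ff_2^W$ be the subspace on which \eqref{eq:cap} has a solution $y$.

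Since $z$ is pulled back, it equals $1$ on all $2^iq$ lifts of some face of $K_1$. Choose an edge of $T_j\setminus U_j$ on that face. For each lift $f$, let $e_f$ be the corresponding edge, and let $\xi_f\in\ff_2^W$ be the indicator of the two edges next to $e_f$ on $f$. These two edges are $j$-private, so $v(\xi_f)$ is the indicator of $e_f$. Hence $v$ is injective on the span of the $\xi_f$, which has dimension $2^iq$, and its values there vanish on $U_j$. For an element of this span that lies in $Q$, the solution $y$ belongs to $Z(X_i,U_j)$. By \eqref{eq:dim}, $Q$ has codimension at least $2^i(q-h)$.

The set $W$ avoids $T_{j'}$ for $j'\neq j$. By ($*$), equation \eqref{eq:cap} is solvable with probability at most $2^{h-2^i(q-h)}$. There are at most $2^h$ choices of $z$. So the probability that some $X_i$ is not good is at most
\[J\sum_{i\geqslant0}2^{2h-2^i(q-h)},\]
which is less than $1/2$ if $q$ is large.

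For each $j$, consider the graphs $M_j(X_i)$ up to and including the first level that is not good. From that level on, if it exists, continue with uniformly random double covers of graphs. By ($*$), this process satisfies (U). We can therefore fix a tower in which all $X_i$ are good and Theorem~\ref{thm:tower} holds for all $J$ towers of graphs.

Take $\eta=\theta/2$ in that theorem, and let $\vp_0$ be the least of the resulting constants. Let $A$ be as in (ii), and let $A'$ be the union of its components that contain a cycle. By the girth bound, $A'$ has at most $\theta|V(A')|/2$ components. Hence
\[b_1(A)\leqslant|E(A')|-|V(A')|+\theta|V(A')|/2\leqslant\theta|V(A)|.\qedhere\]
\end{proof}

\section{Correcting sections}\label{sec:correct}

Let $X$ be a cover of $K$, and let $\tau$ be a finite subtree of its $1$-skeleton. An \emph{outer half-edge} of $\tau$ is a half-edge at a vertex of $\tau$ whose edge is not in $\tau$. A \emph{strand} is a component of $\partial f\cap\tau$, for a face $f$; it may be a single vertex. The boundary of $f$ enters and leaves a strand through two outer half-edges. The \emph{Whitehead graph} $Wh(\tau)$ has the outer half-edges as vertices and the strands as edges. The splicing description used in the next proof is standard, see \cite{CM}.

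\begin{lemma}\label{lem:wh}
The graph $Wh(\tau)$ is simple and $3$-connected.
\end{lemma}

\begin{proof}
For a single vertex, it is the link. Otherwise, an edge $e$ cuts $\tau$ into two subtrees, whose Whitehead graphs $H_1,H_2$ are simple and $3$-connected by induction. Let $u_i\in H_i$ be the half-edges of $e$. Then $Wh(\tau)$ is obtained from $H_1-u_1$ and $H_2-u_2$ by joining the neighbours of $u_1$ to those of $u_2$ by a perfect matching. This matching has at least three edges, and the result is simple.

Delete two vertices. If there is one on each side, both sides stay connected and a matching edge survives. If both are in $H_1$, each remaining component on that side contains a neighbour of $u_1$, and so is joined to the connected graph $H_2-u_2$. The remaining case is symmetric.
\end{proof}

Let $Y$ be a covering of the $1$-skeleton of $X$. A \emph{section} $\varphi$ chooses a vertex of $Y$ over each vertex of $X$. An edge $uv$ is \emph{broken} if its lift starting at $\varphi(u)$ does not end at $\varphi(v)$. A section without broken edges is \emph{parallel}.

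Fix a tower as in Proposition~\ref{prop:tower}, and put $\vp_1=\vp_0/(D\ell^2)$.

\begin{p}\label{prop:decode}
Let $Y$ be a covering of the $1$-skeleton of $X_n$ whose monodromy is trivial around all faces, with at most two exceptions. Every section with $\beta\leqslant\vp_12^n$ broken edges agrees with a parallel section outside at most $2D\ell^2\beta$ vertices.
\end{p}

\begin{proof}
It suffices to halve the number of broken edges by changing at most $D\ell^2\beta$ values of the section, and then to iterate.

An edge lies in a $j$-window for at most $D$ values of $j$. So we can choose $j$ such that at most $D\beta/J$ broken edges lie in $j$-windows. Call a face \emph{active} if it contains a broken edge. Let $A\subseteq M_j(X_n)$ be the union of the arcs $P(f)$ complementary to $W_j(f)$, over all active faces $f$. Then $|V(A)|\leqslant D\ell^2\beta$. By Proposition~\ref{prop:tower}(ii), deleting at most $\theta D\ell^2\beta$ edges turns $A$ into a forest $A^\circ$.

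Let $y$ be the number of broken edges in $j$-windows plus the number of deleted edges. Our constants give
\begin{equation}\label{eq:y}
y\leqslant\beta/(16D^2).
\end{equation}
A broken edge that lies in no $j$-window belongs to $A$. So at most $y$ broken edges lie outside $A^\circ$.

Trivialize $Y$ over each component $\tau$ of $A^\circ$. The section becomes a labelling of the vertices of $\tau$. Give each outer half-edge the label of its vertex. A strand is \emph{faulty} if its two outer half-edges have different labels. Let $x$ be the total number of faulty strands.

A faulty strand contains a broken edge, so it lies on an active face $f$. Let $k_f$ be the number of broken edges in $W_j(f)$ plus the number of deleted edges in $P(f)$. At most $1+k_f$ strands on $f$ contain a broken edge. If $k_f=0$, all broken edges of $f$ lie in the single strand containing $P(f)$. The rest of $\partial f$ is then unbroken, so this strand is not faulty when the monodromy around $f$ is trivial. Since $\sum_fk_f\leqslant Dy$, we obtain
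\begin{equation}\label{eq:x}
x\leqslant2Dy+2.
\end{equation}

Suppose first that $y=0$. Then $x\leqslant2$. By Lemma~\ref{lem:wh}, $Wh(\tau)$ stays connected when its faulty strands are removed. So all outer half-edges of $\tau$ have the same label. Give this label to every vertex of $\tau$, for each $\tau$. The edges of $A^\circ$ become unbroken. The other edges were unbroken, and the values at their ends have not changed. The new section is parallel.

Now suppose that $y\geqslant1$. Mark the outer half-edges of the faulty strands; there are at most $2x$. View the outer half-edges as leaves attached to $\tau$, and remove from $\tau$ the branch vertices of the subtree spanned by the marked leaves. In total, at most $2x$ vertices are removed.

Let $\tau'$ be a component of what remains. At most two of its outer half-edges are marked or lead to a removed vertex, since three would produce a branch vertex in $\tau'$. Delete these from $Wh(\tau')$. The resulting graph is connected by Lemma~\ref{lem:wh}. Its vertices are unmarked outer half-edges of $\tau$, and its edges are strands of $\tau$ that are not faulty. So its vertices have a common label. Give this label to every vertex of $\tau'$.

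After doing this for all $\tau'$, a broken edge either meets a removed vertex, or contains a marked half-edge, or lies outside $A^\circ$ and was already broken. By \eqref{eq:x} and \eqref{eq:y}, the number of broken edges is at most
\[2xD+2x+y\leqslant\big(4(D+1)^2+1\big)y\leqslant8D^2y\leqslant\beta/2.\]
In both cases, only values on $A$ have changed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Present $\pi_1K$ using a spanning tree, with $k$ generators for the remaining edges and one relator for each face. Coverings of the $1$-skeleton of $K$ correspond to $k$-tuples of permutations, and coverings of $K$ to solutions.

Let $f_1\neq f_2$ be faces of $X_n$ over the same face of $K_1$. By Proposition~\ref{prop:tower}(i), the cochain $1_{f_1}+1_{f_2}$ vanishes on every $2$-cycle. So it equals $dc$ for some $1$-cochain $c$. Let $Z$ be the double cover of the $1$-skeleton of $X_n$ defined by $c$. Its monodromy is non-trivial exactly around $f_1$ and $f_2$. As a cover of the $1$-skeleton of $K$, it gives permutations of $N=2^{n+1}\deg(X_0/K)$ points on which each relator moves at most $4$ points.

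Choose $\vp>0$, independently of $n$, such that $(1+2D^2\ell^2)k\vp N\leqslant\vp_12^n$. Suppose that these permutations are $\vp$-close to a solution. We get a finite cover $Y\to K$ and an injection $\iota\colon V(Z)\to V(Y)$ over $K$ that respects all but at most $k\vp N$ edges of $Z$.

The two-element subsets of the fibres of $Y$ form a cover of $K$. Pull it back to $X_n$. Sending a vertex of $X_n$ to the image under $\iota$ of its two lifts in $Z$ defines a section, with at most $k\vp N$ broken edges. By Proposition~\ref{prop:decode}, it agrees with a parallel section outside at most $2D\ell^2k\vp N$ vertices.

The pairs chosen by this parallel section form a double cover of the complex $X_n$. Label its sheets using $\iota$ wherever the two sections agree, and arbitrarily elsewhere. Its cocycle $c'$ then differs from $c$ on at most $(1+2D^2\ell^2)k\vp N\leqslant\vp_12^n$ edges.

Consider the double cover of the $1$-skeleton defined by $c+c'$. Its zero section has at most $\vp_12^n$ broken edges, and $d(c+c')=1_{f_1}+1_{f_2}$. By Proposition~\ref{prop:decode}, it has a parallel section. This is impossible, because the monodromy around $f_1$ exchanges the two sheets.
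\end{proof}

\section{Random groups}

We need one result on subgroups of random groups. It is the main theorem of Calegari and Wilton \cite{CW}, together with the description of their subgroups given in \cite[\S1.4 and \S2]{CW}. The complex $K$ below is their $\overline M(Z)$, with the $4$-valent vertices of the spine $Z$ as vertices.

\begin{te}[\cite{CW}]\label{thm:cw}
Let $G$ be a random group, in the few-relator model or at a density $0<d<1/2$, and let $r$ be its first relator. With probability tending to $1$, there are a finite connected polygonal complex $K$ and a map from $K$ to the presentation complex of $G$ such that:
\begin{enumerate}[(i)]
\item every vertex link of $K$ is the complete graph on four vertices;
\item the $1$-skeleton is immersed, with edges sent to edge paths, and the boundary of each face reads the cyclic word $r$ once;
\item the induced map $\pi_1K\to G$ is injective, with quasiconvex image.
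\end{enumerate}
\end{te}

\begin{proof}[Proof of the Main Theorem]
Let $K$ be given by Theorem~\ref{thm:cw}, and let $u$ be the word read along one of its edges. Two face sides through this edge continue along different edges, by (i). These begin with different letters, by (ii). So $u$ occurs at two different positions in the cyclic words $r^{\pm1}$.

A union bound over pairs of positions shows that, with probability tending to $1$, all such repeated subwords have length at most $c\log L$, where $c=c(k)$. Hence every face of $K$ has between $\ell=\lceil L/(c\log L)\rceil$ and $L\leqslant\ell^2$ sides. For large $L$, Theorem~\ref{thm:poly} applies with $D=4$ to $K$ and to all its finite connected covers. Thus every finite index subgroup of $\pi_1K$ is strongly unstable.

With probability tending to $1$, the group $G$ is hyperbolic and acts properly and cocompactly on a CAT(0) cube complex. In the few-relator model this follows from the $C'(1/6)$ condition and \cite{Wi}. At density $d<1/6$ it is the theorem of Ollivier and Wise \cite{OW}. By Theorem~\ref{thm:agol}, a finite index subgroup of $G$ retracts onto a finite index subgroup of $\pi_1K$. By Lemma~\ref{lem:retract}, $G$ is strongly unstable.
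\end{proof}

\subsection{Examples of unstable systems}\label{sec:ex}

Each group below is virtually torsion-free and acts properly and cocompactly on a simply connected polygonal complex. We apply Theorem~\ref{thm:poly} to the quotient by a torsion-free subgroup of finite index, and then Lemma~\ref{lem:retract}. These examples do not depend on Theorem~\ref{thm:cw}.

\begin{ex}[One-relator groups with torsion]
Let $w$ be a cyclically reduced word whose Whitehead graph is simple and $3$-connected. The Cayley complex of $\langle x_1,\dots,x_k\mid w^n\rangle$, with coinciding faces identified, has this graph as its link and has faces with $n|w|$ sides. So the equation $w^n=1$ is strongly unstable for all large $n$. For instance, the Whitehead graph of $a^2b^2ab^{-1}$ is complete on four vertices. Hence
\[(a^2b^2ab^{-1})^n=1\]
is strongly unstable for all large $n$.
\end{ex}

\begin{ex}[Coxeter groups]
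Let $\Gamma$ be a finite simple $3$-connected graph. Take one involution for each vertex, and impose $(st)^m=1$ for each edge $st$. For $m\geqslant3$, the Davis complex has links $\Gamma$ and faces with $2m$ sides. The group is therefore strongly unstable for all large $m$.
\end{ex}

\begin{ex}[Lattices in Bourdon's buildings]
The right-angled building $I_{p,q}$ of \cite{Bo} has $p$-gonal faces, and its links are complete bipartite graphs $K_{q,q}$. For $q\geqslant3$ and $p\geqslant\ell_0(2q)$, every cocompact lattice in its automorphism group is strongly unstable. For $q=2$ the building is the hyperbolic plane, and the orientable surface groups acting on it are flexibly stable \cite{LLM}.
\end{ex}

\end{document}
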